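\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{rmk}[teo]{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Fi}{{\mathcal F}}
\newcommand{\Ci}{{\mathcal C}}
\newcommand{\Mi}{{\mathcal M}}
\newcommand{\MF}{{\mathsf M}_F}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{One-dimensional lonely branching random walks\\ and a Stefan problem with Brownian free boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
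\maketitle

\begin{abstract}
We determine the scaling limit of random walks on $\Z$ which undergo critical binary branching only when they are alone at their site. On space scale $L$ and time scale $L^2$, with the density measured in units of $\log L$, the system converges from any finite initial measure to a one-phase Stefan problem whose free boundaries are annihilating Brownian motions pushed by the heat flux. We show that this problem is well posed and deduce analogues of the theorems of Kolmogorov and Yaglom. A single particle has descendants at time $t$ with probability asymptotic to $2/(\sigma\sqrt{\pi t}\log t)$, and given that it does, they form a flat plateau between two non-colliding Brownian motions.
\end{abstract}

\section{Introduction: model and results}

In the system of {\em lonely branching random walks} on $\Z$, particles jump independently at rate $1$, with increments drawn from an irreducible probability kernel $(a_x)_{x\in\Z}$ such that
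\begin{equation}\label{kernel}
\sum_x xa_x=0,\qquad \sigma^2:=\sum_x x^2a_x\in(0,\infty),
\end{equation}
and a particle which is alone at its site splits in two or dies, each at rate $\gamma/2>0$. We write $\eta_x(t)$ for the occupation number of $x$ at time $t$, and $|\eta(t)|:=\sum_x\eta_x(t)$. More generally, we let a site with $k$ particles gain one at rate $b(k)/2$ and lose one at rate $b(k)/2$, where
\begin{equation}\label{bass}
b:\N_0\to[0,\infty)\ \text{ has finite support},\qquad b(0)=0,\qquad b\not\equiv0.
\end{equation}
Lonely branching is the case $b(k)=\gamma\one_{\{k=1\}}$. We assume \eqref{kernel} and \eqref{bass} throughout.
\smallskip

The system is noisy only where it is sparse. Since the branching is critical, the mean density follows the heat equation, but a sparse region fluctuates until it is either empty or so crowded that branching stops. The problem is to find the structure which this produces on large scales.
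\smallskip

Lonely branching was singled out in \cite{B03} as the basic case of critical branching at a density-dependent rate. Birkner and Sun analysed a caricature of its Palm distribution in \cite{BS17}, and they proved in \cite{BS19} that the system dies out locally whenever the symmetrized walk is recurrent. The latter result is qualitative. Different families interact, so the Laplace transform methods which lead from independent branching random walks to super-Brownian motion are not available, and we know of no earlier result on the scaling limit, the survival probability of a finite population, or the shape of a cluster. We obtain all three in dimension one.
\medskip

A Poisson ansatz, as in \cite{BS17}, suggests the scaling. Where the density is $\rho$, a site branches at rate $e^{-\rho}$, up to polynomial factors. During time $L^2$, the number of particles on $L$ sites then fluctuates by $(L^3e^{-\rho})^{1/2}$, which is comparable to its mean $L\rho$ when $\rho\approx\log L$. We therefore put
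\begin{equation}\label{scaling}
u^L_t(y):=\frac{\eta_{\lfloor\sigma Ly\rfloor}(L^2t)}{\log L},\quad y\in\R,\qquad\qquad N:=\sigma L\log L,
\end{equation}
so that $\int u^L_t=|\eta(L^2t)|/N$. As $L\to\infty$, the noise should become infinitely strong where $0<u<1$ and disappear where $u>1$.

The following martingale problem expresses this. Let $\MF$ be the space of finite measures on $\R$ with the weak topology. We write $|\mu|$ for the total mass of $\mu$ and identify densities with measures. Let $P_t$ be the semigroup of standard Brownian motion and $g_t$ its kernel. A continuous $\MF$-valued process $u$, adapted to a filtration $(\Fi_t)$ which satisfies the usual conditions, {\em solves} MP($\mu$) if $u_0=\mu$, $u_t$ has a density for all $t>0$, and:
\begin{itemize}
\item[(M1)] For $\phi\in C_c^\infty(\R)$, the process $\Mi_t(\phi):=\la u_t,\phi\ra-\la\mu,\phi\ra-\frac12\int_0^t\la u_s,\phi''\ra\,ds$ is a martingale, and $\Mi(\phi)$, $\Mi(\psi)$ are orthogonal if $\phi$, $\psi$ have disjoint supports.
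\item[(M2)] For a.e.\ $t>0$, almost surely $u_t(y)\notin(0,1)$ for a.e.\ $y$.
\item[(M3)] For a.e.\ $s>0$, almost surely $u_t\le P_{t-s}(u_s\vee1)$ for all $t>s$.
\end{itemize}
No quadratic variation is prescribed, but these conditions nevertheless determine the process. To describe it, let $\Ci$ be the set of bounded functions which are at least $1$ on a finite union of bounded intervals and vanish elsewhere, up to null sets. We call the maximal such intervals the {\em islands} of $f\in\Ci$ and denote their number by $n(f)$.

\begin{teo}\label{thm:limit}
For every $\mu\in\MF$, the problem {\rm MP($\mu$)} has a solution, which is unique in law. Almost surely $u_t\in\Ci$ for all $t>0$ and $n(u_t)$ is non-increasing, and $\E[n(u_t)]\le|\mu|/\sqrt{\pi t}$. Between the times at which $n(u_t)$ drops, the endpoints $X_1<\dots<X_{2n}$ of the islands and the excess $w_t:=(u_t-1)_+$ satisfy
\begin{equation}\label{stefan}
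\begin{aligned}
dX_i(t)&=dB_i(t)+(-1)^i\,dK_i(t),\\
d\la w_t,\phi\ra&=\tfrac12\la w_t,\phi''\ra\,dt-\sum_i\phi(X_i(t))\,dK_i(t),\qquad\phi\in C_c^\infty(\R),\\
w_t&=0\quad\text{outside }\textstyle\bigcup_i\,(X_{2i-1}(t),X_{2i}(t)),
\end{aligned}
\end{equation}
where the $B_i$ are independent standard Brownian motions and the $K_i$ are continuous and non-decreasing. Pathwise uniqueness holds for \eqref{stefan}.
\end{teo}

Thus $w$ solves the heat equation on the islands, and $K_i$ is the heat which has left through the endpoint $X_i$. Without the $B_i$, this is the classical one-phase Stefan problem with unit latent heat. When two endpoints meet, an island disappears or two islands merge.

Our main result is that this process is the scaling limit of the particle system.

\begin{teo}\label{thm:conv}
For each $L$, start the system from a finite deterministic configuration, and suppose that $u^L_0\to\mu$ in $\MF$ as $L\to\infty$. Then $u^L$ converges in distribution in $D([0,\infty),\MF)$ to the solution $u$ of {\rm MP($\mu$)}. Moreover, if $t_L\to t>0$, then $u^L_{t_L}$ converges to $u_t$ in distribution in $L^1(\R)$.
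\end{teo}

The second statement concerns the occupation numbers themselves, without spatial averaging. Theorem~\ref{thm:conv} also leads to the long-time behaviour of a fixed population.

\begin{teo}\label{thm:yaglom}
Let $b(1)>0$, and let $\eta(0)$ be a fixed configuration of $m\ge1$ particles. Then
\begin{equation}\label{kolm}
\P(\eta(t)\ne0)\sim\frac{2m}{\sigma\sqrt{\pi t}\,\log t}\qquad\text{as }t\to\infty.
\end{equation}
Conditioned on $\eta(t)\ne0$, the profile $y\mapsto\frac{2}{\log t}\,\eta_{\lfloor\sigma\sqrt t\,y\rfloor}(t)$ converges in distribution in $L^1(\R)$ to $\one_{(\alpha,\beta)}$, where $(\alpha,\beta)$ has density $\frac{\beta-\alpha}{2\sqrt\pi}\,e^{-(\alpha^2+\beta^2)/2}$ on $\{\alpha<\beta\}$. In particular,
\begin{equation}\label{rayleigh}
\P\big(|\eta(t)|>y\,\sigma\sqrt t\log t\ \big|\ \eta(t)\ne0\big)\longrightarrow e^{-y^2},\qquad y\ge0.
\end{equation}
\end{teo}

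\begin{cor}\label{cor:palm}
Let $b(1)>0$, and let $\eta(0)$ be stationary and ergodic with $\E[\eta_0(0)]=\theta\in(0,\infty)$. Under the Palm distribution $d\widehat\P_t:=\theta^{-1}\eta_0(t)\,d\P$, the same profile converges in distribution in $L^1_{\rm loc}(\R)$ to $\one_{(\alpha,\beta)}$, where now $(\alpha,\beta)$ has density $\frac{\beta-\alpha}{2\sqrt\pi}\,e^{-(\beta-\alpha)^2/4}$ on $\{\alpha<0<\beta\}$. Its value at $y=0$ tends to $1$ in probability.
\end{cor}

\begin{rmk}\rm
1.\ None of the limits depends on $b$. The condition $b(1)>0$ in Theorem~\ref{thm:yaglom} is needed because otherwise the last particle cannot die. For independent critical branching, the survival probability is of order $1/t$ and the Yaglom limit is exponential. In contrast, \eqref{kolm} with $m=1$ has the form of the survival probability of the voter model \cite{BG80}, divided by the height $\frac12\log t$ of the plateau. We do not treat dimension two.
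\smallskip

\noindent
2.\ If $\mu$ has a density bounded by $1$, then $w\equiv0$ and $u$ is the continuum voter model of \cite{E97,DEFKZ00}, see also \cite{HOV21}. Deterministic Stefan problems are known to arise as hydrodynamic limits, for instance in \cite{LV06}. Stefan problems with noise in the bulk are studied in \cite{KM16,LS24}, among others. M\"uller \cite{M18} allows Brownian noise in the motion of the boundary under Robin conditions, and remarks that the case of a Dirichlet condition with a flux-driven boundary, which is the type that appears in \eqref{stefan}, seems to lie outside his framework.
\smallskip

\noindent
3.\ Several ideas in the proofs have precedents. A martingale problem in which a constraint on the states replaces the quadratic variation is used in \cite{BHO16} for symbiotic branching. Two-point functions are used to control interfaces in \cite{T95,CD95}, and our Lemma~\ref{lem:KM} is a multi-point version based on non-colliding Brownian motions \cite{KM59}. Section~\ref{Sect:limitpoints} contains a two-block estimate in the sense of \cite{KL99}, proved here by a variance computation.
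\end{rmk}

\begin{rmk}[Relation to random walks with self-blocking immigration, \cite{BS17}]\rm
The caricature in \cite{BS17} freezes the ancestral line of a typical particle and suppresses all branching away from it. Its particle cloud has mass of order $\sqrt t\log t$ and, in units of $\log t$, the deterministic profile $\int_{|y|}^\infty g_1$. This led to the conjecture, repeated in \cite{BS19}, that $\eta_0(t)$ grows like $\log t$ under the Palm distribution. Corollary~\ref{cor:palm} shows that the caricature gives the correct height and the correct order of the mass. The true cluster has a different shape: it is flat and has sharp random edges.
\end{rmk}

Section~\ref{Sect:rate} estimates the branching rate at high and at low density, and Section~\ref{Sect:limitpoints} uses these estimates to show that all limit points of $u^L$ solve MP($\mu$). Theorems~\ref{thm:limit} and \ref{thm:conv} are proved in Section~\ref{Sect:mp}, and Theorem~\ref{thm:yaglom} and Corollary~\ref{cor:palm} in Section~\ref{Sect:survival}. Appendix~\ref{App:unique} proves pathwise uniqueness for \eqref{stefan}, and Appendix~\ref{App:voter} collects what we need about the continuum voter model.

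\section{The branching rate at high and at low density}\label{Sect:rate}

Let $p_t(x)$ be the transition probability of the walk, and $(p_t*\eta)_x:=\sum_yp_t(x-y)\eta_y$. The local central limit theorem gives $\sup_xp_t(x)\le Ct^{-1/2}$. Constants $c,C$ may depend on $a$, $b$ and the parameters fixed in the argument at hand, but not on $L$.

We use three elementary facts. They hold for finite deterministic initial configurations and, by monotone approximation, for bounded ones (see \cite[Sect.~2.2]{B03} or \cite[Sect.~1]{BS19} for the construction of the infinite system). First, ordered initial configurations can be coupled so that they stay ordered: move matched particles together, and use the same branching events at sites where the two occupation numbers agree. Second, $s\mapsto(p_{t-s}*\eta(s))_x$ is a martingale. Hence $\E[\eta_x(t)]=(p_t*\eta(0))_x$, and computing its bracket gives
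\begin{equation}\label{variance}
\Var\eta_x(t)=\sum_y\eta_y(0)\,p_t(x-y)\big(1-p_t(x-y)\big)+\int_0^t\sum_yp_{t-s}(x-y)^2\,\E[b(\eta_y(s))]\,ds.
\end{equation}
Third, let $h:\Z\to[0,1)$ be summable and put $h_s(y):=\sum_xp_{t-s}(x-y)h(x)$. Then
\begin{equation}\label{expmart}
\E\Big[e^{-V}\prod_y(1-h(y))^{\eta_y(t)}\Big]=\prod_y(1-h_0(y))^{\eta_y(0)},\qquad
V:=\int_0^t\sum_y\frac{b(\eta_y(s))\,h_s(y)^2}{2(1-h_s(y))}\,ds.
\end{equation}
Indeed, $\prod_y(1-h_s(y))^{\eta_y(s)}$ is a martingale for independent walks, and branching at $y$ multiplies it by $(1-h_s(y))^{\pm1}$, each at rate $b(\eta_y)/2$.

The first two lemmas make the two halves of the Poisson ansatz precise.

\begin{lem}\label{lem:high}
Let $\delta\in(0,1]$ and $T<\infty$. For all large $L$, if $\eta(0)$ is bounded and $\eta_x(0)\ge(1+\delta)\log L$ for all $x$, then
\[
\Var\eta_x(t)\le2\,\E[\eta_x(t)]\qquad\text{for all }x\in\Z,\ t\le TL^2.
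\]
\end{lem}

\begin{lem}\label{lem:low}
Let $b(k_0)>0$ and $\eps\in(0,\frac12]$, and fix $r$ with $\sup_xp_r(x)\le\eps$. If $\eta(0)$ is finite and $\eta_x(0)\ge k_0$, then
\[
\exp\big(-(1+\eps)(p_r*\eta(0))_x\big)\le C\,\E\int_0^rb(\eta_x(s))\,ds.
\]
\end{lem}

We will use Lemma~\ref{lem:high} through the following consequence. Put
\[
P^L_tf(y):=\sum_xp_{L^2t}(x)f\Big(y-\frac{x}{\sigma L}\Big),\qquad
\Lambda^L_t(J):=\frac1{N^2}\int_0^{L^2t}\sum_{x\in\sigma LJ}b(\eta_x(s))\,ds,\quad J\subset\R.
\]

\begin{lem}\label{lem:var}
Let $\delta\in(0,1]$ and $T<\infty$. For all large $L$, all finite $\eta(0)$ and all $t\le T$, we have pointwise on $\R$, with $e:=2(P^L_tu^L_0+3)/\log L$,
\begin{align}
\E\big[\big(u^L_t-P^L_t(u^L_0\vee1)-2\delta\big)_+^2\big]&\le e,\label{U1}\\
\Var u^L_t&\le2\,P^L_tu^L_0\cdot\big(P^L_t(1-u^L_0)_++2\delta\big)+e.\label{U2}
\end{align}
Moreover, for $L^{-2}\le t\le T$ and every interval $J$ of length $1$,
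\begin{equation}\label{U3}
\E[\Lambda^L_t(J)]\le C\sqrt t\,\big(|u^L_0|+1\big).
\end{equation}
\end{lem}

\noindent
{\bf Proof of Lemma~\ref{lem:high}.}
We show that a high local density and a low branching rate sustain each other. Choose $\eps\in(0,\frac12)$ with
\[
(1-\eps)^2(1+\tfrac\delta2)\ge1+\tfrac\delta4,\qquad(1+\eps)(1+\tfrac\delta2)\le1+\tfrac{3\delta}4.
\]
Put $\lambda:=40/\delta$, fix $r\ge1$ with $\lambda\sup_xp_r(x)\le\eps$, and let $D:=L^3$ and $n_*:=\lceil TL^2\rceil$. Call $(x,n)\in\Z\times\N_0$ {\em good} if $(p_r*\eta(nr))_x\ge(1+\delta/2)\log L$, and {\em bad} otherwise. All $(x,0)$ are good.

If $h=(1-\eps)\one_{\{x\}}$ and $t\le2r$, then $V$ in \eqref{expmart} is bounded by a constant. Since $b(k)\le C\eps^k$, this gives $\E[b(\eta_x(t))]\le C\exp(-(1-\eps)(p_t*\eta(0))_x)$ for any initial configuration. Write $p_s=p_{s-r}*p_r$ and use the Markov property. For large $L$ we find that, on the event that $(y,n)$ is good for all $|y-x|\le D$,
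\begin{equation}\label{rare}
\E[b(\eta_x(nr+s))\mid\Fi_{nr}]\le CL^{-1-\delta/4},\qquad r\le s\le2r.
\end{equation}

Now fix $x$ and $1\le n\le n_*$. Let $G_k$ be the event that $(y,k)$ is good for all $|y-x|\le2D$, and let $G:=\bigcap_{k<n}G_k$. We claim that
\begin{equation}\label{step}
\P\big(G,\ (x,n)\text{ is bad}\big)\le CL^{-9}.
\end{equation}
Apply \eqref{expmart} with $t=nr$ and $h(y)=\lambda p_r(x-y)$. Since $h\le\eps$, we have $1-h\ge e^{-(1+\eps)h}$. If $(x,n)$ is bad, the product on the left is therefore at least $L^{-\lambda(1+3\delta/4)}$, while the right side is at most $L^{-\lambda(1+\delta)}$. Hence
\[
\P\big((x,n)\text{ is bad},\ V\le\log L\big)\le L^{1-\lambda\delta/4}=L^{-9}.
\]
It remains to bound $V$ on $G$. By Chebyshev's inequality, the sites with $|y-x|>D$ contribute at most $Ct^2/D^2\le1$. Thus
\[
V\le1+\sum_{k=0}^{n-1}V_k,\qquad V_k:=\int_{kr}^{(k+1)r}\sum_{|y-x|\le D}b(\eta_y(s))\,h_s(y)^2\,ds\le\|b\|_\infty\lambda r.
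\]
For $k\ge1$ let $V'_k:=V_k\one_{G_{k-1}}$. By \eqref{rare} and $\sum_yh_s(y)^2\le C(t+r-s)^{-1/2}$, there are deterministic $q_k$ such that
\[
\E[V_k'\mid\Fi_{(k-1)r}]\le q_k,\qquad\sum_kq_k\le CL^{-1-\delta/4}\sqrt{t+r}\le1.
\]
As the $V'_k$ are uniformly bounded, $\E[e^{18V_k'}\mid\Fi_{(k-1)r}]\le1+Cq_k$. We use this successively over even $k$ and over odd $k$, and obtain $\E[\exp(9\sum_kV_k')]\le C$ from the Cauchy--Schwarz inequality. So $\P(G,\,V>\log L)\le CL^{-9}$, which proves \eqref{step}.

For a given $x$, the set $\{(y,n):0\le n\le n_*,\ |y-x|\le2D(n_*+1-n)\}$ has at most $CL^7$ points. Applying \eqref{step} to a bad point with minimal $n$ shows that the set contains a bad point with probability at most $CL^{-2}$. Together with \eqref{rare}, this yields $\E[b(\eta_x(t))]\le1/L$ for all $x$ and $r\le t\le TL^2$, if $L$ is large. The integral in \eqref{variance} is then at most $\|b\|_\infty r+C\sqrt T$, which is less than $\log L\le\E[\eta_x(t)]$ for large $L$.
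\qed
\bigskip

\noindent
{\bf Proof of Lemma~\ref{lem:low}.}
Let $h\uparrow\one_{\{x\}}$ in \eqref{expmart} and use $V\ge0$. This gives
\[
\P(\eta_x(r)=0)\ge\prod_y(1-p_r(x-y))^{\eta_y(0)}\ge\exp\big(-(1+\eps)(p_r*\eta(0))_x\big).
\]
To reach $0$, the process $\eta_x$ must jump from $k_0$ to $k_0-1$. Such jumps occur at rate at most $(k_0+b(k_0)/2)\one_{\{\eta_x=k_0\}}\le Cb(\eta_x)$.
\qed
\bigskip

\noindent
{\bf Proof of Lemma~\ref{lem:var}.}
Couple $\eta\le\bar\eta$, where $\bar\eta_x(0):=\eta_x(0)\vee\lceil(1+\delta)\log L\rceil$. Let $m$ and $\bar m$ be the means of $\eta_x:=\eta_x(t)$ and $\bar\eta_x:=\bar\eta_x(t)$. Lemma~\ref{lem:high} gives $\E[(\eta_x-\bar m)_+^2]\le\Var\bar\eta_x\le2\bar m$, which implies \eqref{U1}. Next,
\[
\Var\eta_x\le\E[\eta_x\bar\eta_x]-m^2=m(\bar m-m)+\Cov(\eta_x,\bar\eta_x)\le m(\bar m-m)+\tfrac12\Var\eta_x+\bar m,
\]
which implies \eqref{U2}. Finally, the Chebyshev and Cauchy--Schwarz inequalities give $\sum_{|x|\le2\sigma L\sqrt t}p_s(x)^2\ge c/(L\sqrt t)$ for $s\le L^2t$. Sum \eqref{variance}, at time $L^2t$, over all $x$ within distance $2\sigma L\sqrt t$ of $\sigma LJ$, and use \eqref{U2}. We get
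\[
\frac{cN^2}{L\sqrt t}\,\E[\Lambda^L_t(J)]\le CL(\log L)^2\big(|u_0^L|+1\big),
\]
which is \eqref{U3}.
\qed

\section{Limit points of the particle system}\label{Sect:limitpoints}

The bound \eqref{U3} on the total amount of branching will be used three times. It gives tightness, it rules out oscillations of $u^L$ on small scales, and together with Lemma~\ref{lem:low} it rules out densities in $(0,1)$.

\begin{prop}\label{prop:lp}
If $u_0^L\to\mu$, then $(u^L)$ is tight in $D([0,\infty),\MF)$ and every limit point solves {\rm MP($\mu$)}. If a subsequence is realized on one probability space so that $u^L\to u$ almost surely, then along a further subsequence
\begin{equation}\label{strong}
\E\|u^L_t-u_t\|_1\to0\qquad\text{for a.e. }t>0.
\end{equation}
\end{prop}

\subsection{Proof of Proposition~\ref{prop:lp} (tightness and martingale property)}

For $\phi\in C_b^\infty(\R)$ let $A^L\phi(y):=L^2\sum_xa_x\big(\phi(y+\frac x{\sigma L})-\phi(y)\big)$. By \eqref{kernel}, $\|A^L\phi\|_\infty\le\frac12\|\phi''\|_\infty$ and $A^L\phi\to\frac12\phi''$ uniformly. We have
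\[
\la u^L_t,\phi\ra=\la u_0^L,\phi\ra+\int_0^t\la u^L_s,A^L\phi\ra\,ds+\Mi^L_t(\phi)+\widetilde\Mi^L_t(\phi),
\]
where the martingales $\Mi^L$ and $\widetilde\Mi^L$ come from the branching and from the motion. In particular $|u^L_t|$ is a martingale, and for every stopping time $S\le T$,
\begin{equation}\label{drift}
\big|\E\la u^L_S,\phi\ra-\la u^L_0,\phi\ra\big|\le\tfrac12T\|\phi''\|_\infty|u_0^L|.
\end{equation}
Fix a smooth $\chi:\R\to[0,1]$ which vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$, and put $\chi_R:=\chi(\cdot/R)$. Doob's inequality for $|u^L_t|$, and \eqref{drift} with $\phi=\chi_R$, give compact containment.

Let $\phi\in C_c^\infty(\R)$. Then $\E[\widetilde\Mi^L_t(\phi)^2]\le t\|\phi'\|_\infty^2|u^L_0|/N\to0$. The jumps of $\Mi^L(\phi)$ are $O(1/N)$, and by \eqref{U3} and the strong Markov property,
\[
\E\big[(\Mi^L_{S+h}(\phi)-\Mi^L_S(\phi))^2\big]\le C(\sqrt h+L^{-1}),\qquad S,h\le T.
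\]
The criteria of Aldous and Jakubowski \cite{J86} now show that $(u^L)$ is tight, and limit points are continuous because the jumps vanish. The martingales $\Mi^L(\phi)$ are bounded in $L^2$ on bounded time intervals, so their limits $\Mi(\phi)$ are martingales. If $\phi$ and $\psi$ have disjoint supports, then $[\Mi^L(\phi),\Mi^L(\psi)]=0$ for large $L$. For martingales with uniformly bounded jumps, convergence in law implies joint convergence with the covariations \cite[Sect.~VI.6]{JS03}. This proves (M1).

\subsection{Proof of Proposition~\ref{prop:lp} (constraints on the density)}

Assume that $u^L\to u$ almost surely. By \eqref{U2}, $\E[u^L_t(y)^2]$ is bounded for each $t>0$, so $\E[u_t]=P_t\mu$. The local central limit theorem and Scheff\'e's lemma then give, for $s\ge0$ and $h_L\to h>0$,
\begin{equation}\label{smoothconv}
\E\|P^L_{h_L}u^L_s-P_hu_s\|_1\to0.
\end{equation}
Apply \eqref{variance} conditionally on $u^L_{t-h}$, bound one factor of the squared transition probability by its supremum, and integrate over $t$ and $y$. With $I_R:=[-R-2,R+2]$, and using \eqref{U3}, we obtain
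\begin{multline*}
\E\int_h^T\!\!\int_{-R}^R\big(u^L_t-P^L_hu^L_{t-h}\big)^2\,dy\,dt\\
\le\frac{T|u^L_0|}{\log L}+C\sum_{k\in\Z}\E\big[\Lambda^L_T([k,k+1))\big]\int_0^h\sum_xp_{L^2s}(x)\one_{I_R}\Big(k+\frac x{\sigma L}\Big)\frac{ds}{\sqrt s}
\le o(1)+C_{R,T}\sqrt h.
\end{multline*}
The expected mass of $u^L_t$ outside $[-R,R]$ is small for large $R$, uniformly in $L$ and $t\le T$. In view of \eqref{smoothconv}, $(u^L)$ is therefore Cauchy in $L^1(\Omega\times[0,T]\times\R)$. Its limit is a density of $u$, and \eqref{strong} follows.

Fix $\eps$ and $r$ as in Lemma~\ref{lem:low}. That lemma, the Markov property and \eqref{U3} show that for large $L$,
\[
\int_0^T\!\!\int_{-R}^R\P\big(u^L_t(y)\ge\eps,\ P^L_{r/L^2}u^L_t(y)\le1-\eps\big)\,dy\,dt\le CL^{1-\eps^2}\frac{N^2}{L^3}\longrightarrow0.
\]
Both $u^L$ and $P^L_{r/L^2}u^L$ converge to $u$ in $L^1(\Omega\times[0,T]\times\R)$. Hence $u\notin(\eps,1-\eps)$ almost everywhere, and (M2) follows.

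Finally, let $s$ be a time at which \eqref{strong} holds, and let $t>s$ be rational. Apply \eqref{U1} conditionally on $u^L_s$, and let $L\to\infty$ and then $\delta\downarrow0$. This gives $u_t\le P_{t-s}(u_s\vee1)$ almost surely, as an inequality between measures. By continuity it holds for all $t>s$. This proves (M3) and shows that $u_t$ has a density for all $t>0$.
\qed

\section{The martingale problem and Theorems~\ref{thm:limit} and \ref{thm:conv}}\label{Sect:mp}

Throughout this section $u$ is an arbitrary solution of MP($\mu$). The key observation is that the indicator $z$ of the vacant set is a subsolution of the heat equation up to a martingale. The expectation of an alternating product $u(x_1)z(x_2)u(x_3)\cdots$ is then a subsolution on $\{x_1<x_2<\cdots\}$ which vanishes on the boundary. With two factors this shows that there are finitely many islands, and with more factors that no new island can appear. The equations \eqref{stefan} then follow from (M1). To get uniqueness from time $0$, when there may be infinitely many islands, we compare $u\wedge1$ with the continuum voter model.

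\subsection{The excess over level one}

Letting $s\downarrow0$ in (M3) gives
\begin{equation}\label{bound}
u_t\le1+P_t\mu\qquad\text{for all }t>0.
\end{equation}
The martingales in (M1) are thus bounded on bounded time intervals, and the martingale property extends to Schwartz functions. Consequently $\E[u_t\mid\Fi_s]=P_{t-s}u_s$.

Call a time $s$ {\em regular}, for a given realization, if the properties in (M2) and (M3) hold at $s$. Almost surely, a.e.\ time is regular. For regular $s$ and all $t>s$ we have $(u_t-1)_+\le P_{t-s}(u_s-1)_+$. So $\la(u_s-1)_+,P_{T-s}\phi\ra$ is non-increasing along regular $s<T$ when $\phi\ge0$, and the weak limits
\[
w_t:=\lim_{s\downarrow t,\ s\text{ regular}}(u_s-1)_+,\qquad t\ge0,
\]
exist. The process $w$ is adapted and right-continuous, it equals $(u_t-1)_+$ for a.e.\ $t$, and $w_t\le P_{t-s}w_s$ for all $0\le s<t$. Being a subsolution of the heat equation, it satisfies
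\begin{equation}\label{weq}
\la w_t,\phi\ra=\la w_0,\phi\ra+\frac12\int_0^t\la w_s,\phi''\ra\,ds-K_t(\phi),\qquad K_t(\phi):=\int_{(0,t]\times\R}\phi(y)\,K(ds,dy),
\end{equation}
for a non-negative measure $K$. Put
\begin{equation}\label{kappa}
\kappa_t:=K_t(1)=|w_0|-|w_t|=\|P_tw_0-w_t\|_1\le|\mu|.
\end{equation}
By right-continuity, $\E[\kappa_t]\to0$ as $t\downarrow0$. Let $v:=u-w$ and $z:=1-v$. For every $t\ge0$ these are functions with values in $[0,1]$, and $u_tz_t=0$ for a.e.\ $t$. By (M1) and \eqref{weq},
\begin{equation}\label{veq}
d\la v_t,\phi\ra=\tfrac12\la v_t,\phi''\ra\,dt+dK_t(\phi)+d\Mi_t(\phi).
\end{equation}

\begin{lem}\label{lem:initial}
Almost surely $v_0=\mu^{\rm ac}\wedge1$ and $w_0=\mu-v_0$, where $\mu^{\rm ac}$ is the density of the absolutely continuous part of $\mu$.
\end{lem}

\noindent
{\bf Proof.}
Let $f_t:=1\wedge P_tw_0$. For a.e.\ $t$ we have $w_tz_t=0$ almost surely, and so $\la f_t,z_t\ra\le\kappa_t$. Moreover, $\E[z_t\mid\Fi_0]=1-P_tv_0-\E[P_tw_0-w_t\mid\Fi_0]$. Hence $\E\la f_t,1-P_tv_0\ra\le2\E[\kappa_t]$. As $t\downarrow0$, Fatou's lemma gives $w_0^{\rm ac}(1-v_0)=0$. The claim follows, since $\mu=v_0+w_0$ and $v_0\le1$.
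\qed

\subsection{The islands}

Let $j_\delta:=\delta^{-1}j(\cdot/\delta)$, where $j$ is a smooth probability density supported in $(-1,1)$. Under $\mathrm E_x$, let $W$ be a standard Brownian motion in $\R^k$ started at $x$. Let $T_\delta$ be the first time at which two of its coordinates are at distance $2\delta$.

\begin{lem}\label{lem:KM}
Let $f^1,\dots,f^k$ be alternately equal to $u$ and $z$, starting with either. Let $S$ be a bounded stopping time, and suppose that $S$ is bounded away from $0$ or that $\mu$ has a bounded density. Then for $A\in\Fi_S$, $t>0$ and a.e.\ $x_1<\dots<x_k$,
\[
\E\Big[\one_A\prod_if^i_{S+t}(x_i)\Big]\le\E\Big[\one_A\,\mathrm E_x\Big[\prod_if^i_S(W^i_t);\ T_0>t\Big]\Big].
\]
\end{lem}

\noindent
{\bf Proof.}
By \eqref{bound}, the $f^i$ are bounded by a constant from time $S$ on. Put $f^{i,\delta}:=f^i*j_\delta$ and
\[
F(t,x):=\E\Big[\one_A\prod_if^{i,\delta}_{S+t}(x_i)\Big].
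\]
This function is right-continuous in $t$ and smooth in $x$, with bounded derivatives. If all gaps $x_{i+1}-x_i$ are at least $2\delta$, then the martingale parts of the factors are orthogonal by (M1). The factors are non-negative, and by \eqref{veq} the measure $K$ can only decrease them. For such $x$, It\^o's product rule therefore gives
\[
F(t,x)-F(s,x)\le\frac12\int_s^t\Delta F(r,x)\,dr,\qquad 0\le s<t.
\]
Mollify $F$ in time from the right, apply It\^o's formula along $W$, and remove the mollification. This yields
\begin{equation}\label{KM1}
F(t,x)\le\mathrm E_x[F(0,W_t);\,T_\delta>t]+\mathrm E_x[F(t-T_\delta,W_{T_\delta});\,T_\delta\le t].
\end{equation}
Let $T^i_\delta$ be the first time at which $W^{i+1}-W^i=2\delta$. The last term in \eqref{KM1} is at most
\[
C\sum_i\mathrm E_x\big[e^i_\delta\big(t-T^i_\delta,W^i_{T^i_\delta}\big);\,T^i_\delta\le t\big],\qquad e^i_\delta(r,y):=\E\big[f^{i,\delta}_{S+r}(y)\,f^{i+1,\delta}_{S+r}(y+2\delta)\big].
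\]
Since $uz=0$ almost everywhere, Lebesgue's differentiation theorem shows that $e^i_\delta\to0$ boundedly and almost everywhere as $\delta\downarrow0$. The sum and the difference of $W^i$ and $W^{i+1}$ are independent Brownian motions, so $(T^i_\delta,W^i_{T^i_\delta})$ has a density, which converges in $L^1$ as $\delta\downarrow0$. The last term in \eqref{KM1} thus tends to $0$. For a.e.\ $x$, the other two terms converge to the two sides of the claim.
\qed

\begin{lem}\label{lem:islands}
For all $t>0$ and $r\in\R$,
\begin{equation}\label{twopoint}
\E\int u_t(y)z_t(y+r)\,dy\le\frac{|\mu|\,|r|}{\sqrt{\pi t}},\qquad\quad\E[n(u_t)]\le\frac{|\mu|}{\sqrt{\pi t}}.
\end{equation}
Almost surely, the following hold on $(0,\infty)$: $u_t\in\Ci$, $v_t=\one_{\{u_t>0\}}$, $v$ is continuous in $L^1(\R)$, and $n(u_t)$ is non-increasing and right-continuous. If $\mu\in\Ci$, they hold on $[0,\infty)$.
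\end{lem}

\noindent
{\bf Proof.}
Two Brownian motions at distance $|r|$ avoid each other for time $t$ with probability at most $|r|/\sqrt{\pi t}$. Apply Lemma~\ref{lem:KM} with $k=2$ between the times $s$ and $t$, bound $z_s$ by $1$, integrate over translations and let $s\downarrow0$. This gives the first bound in \eqref{twopoint} for a.e.\ $r$, and by continuity for all $r$. The case $r=0$ shows that $v_t=\one_{\{u_t>0\}}$ almost surely, for each fixed $t$. Since $v\le u$, we also get $\E\|v_t-v_t(\cdot+r)\|_1\le2|\mu||r|/\sqrt{\pi t}$. By Fatou's lemma, the total variation of $v_t$ has mean at most $2|\mu|/\sqrt{\pi t}$. So $u_t\in\Ci$ almost surely, and the second bound holds.

A function $f\in\Ci$ has at most $n$ islands if and only if the product of $2n+1$ alternating factors $f,\one_{\{f=0\}},\dots,f$ vanishes a.e.\ on $\{x_1<\dots<x_{2n+1}\}$. By Lemma~\ref{lem:KM}, $n(u_q)$ is therefore almost surely non-increasing along rational $q>0$.

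Now let $t>0$ be arbitrary and let $q\to t$ through the rationals. The $v_q$ are indicators of a bounded number of intervals, $v_q\le u_q\le Cv_q$ by \eqref{bound}, and $u_q\to u_t$ weakly. So $(v_q)$ is relatively compact in $L^1$, and any limit $\bar v$ is the indicator of a finite union of bounded intervals with $\bar v\le u_t\le C\bar v$. Thus $u_t\in\Ci$ and $v_q\to\one_{\{u_t>0\}}$ in $L^1$. It follows that $v_t=\one_{\{u_t>0\}}$, that $v$ is continuous in $L^1$, and that $n(u_t)$ is lower semicontinuous.

Finally, for $n\in\N_0$ and rational $0<s<T$, apply Lemma~\ref{lem:KM} with $S:=T\wedge\inf\{t\ge s:n(u_t)\le n\}$ and $A:=\{n(u_S)\le n\}$. By lower semicontinuity, $A$ contains $\{S<T\}$. On $A$ we get $n(u_{S+t})\le n$ for all rational $t>0$, and hence for all $t>0$. So $n(u_t)$ is non-increasing, and being lower semicontinuous it is right-continuous. If $\mu\in\Ci$, then $v_0=\one_{\{\mu>0\}}$ by Lemma~\ref{lem:initial}, and the same arguments include time $0$.
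\qed

\subsection{The motion of the endpoints}

Fix $s>0$, or $s\ge0$ if $\mu\in\Ci$. The times at which $n(u_t)$ drops divide $[s,\infty)$ into finitely many {\em stages} $[S,S')$. By Lemma~\ref{lem:islands}, the endpoints $X_1<\dots<X_{2n}$ are continuous during each stage, and $w_t=(u_t-1)_+$ is weakly continuous on $[s,\infty)$.

\begin{lem}\label{lem:sde}
The equations \eqref{stefan} hold during each stage, with a standard Brownian motion $B$ in $\R^{2n}$ which is independent of $\Fi_S$. For each $f\in\Ci$, the problem {\rm MP($f$)} has a unique law $\mathbf P_f$. The conditional law of $(u_{s+t})_{t\ge0}$ given $\Fi_s$ is $\mathbf P_{u_s}$.
\end{lem}

\noindent
{\bf Proof.}
If $\Phi'=\phi$, then during a stage \eqref{veq} reads
\begin{equation}\label{ends}
\sum_i(-1)^i\big(d\Phi(X_i)-\tfrac12\phi'(X_i)\,dt\big)=dK_t(\phi)+d\Mi_t(\phi).
\end{equation}
While no $X_i$ lies in the support of $\phi$, the left side vanishes. The continuous martingale $\Mi(\phi)$ then has finite variation, so it and $K_t(\phi)$ are both constant. Hence $K(dt,dy)=\sum_i\delta_{X_i(t)}(dy)\,dK_i(t)$ for non-decreasing processes $K_i$, which are continuous because $w$ is.

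By stopping, we may assume that the $X_i$ stay in given disjoint compact intervals $J_i$. Take $\phi=1$ near $J_i$ and $\phi=0$ near the other intervals. Then \eqref{ends} shows that $dB_i:=dX_i-(-1)^idK_i=(-1)^id\Mi(\phi)$. So the $B_i$ are local martingales, and they are orthogonal by (M1). Next take $\phi(y)=y$ near $J_i$ and $\phi=0$ near the other intervals. Comparing the finite variation parts in \eqref{ends} gives
\[
X_i\,dK_i+\tfrac12(-1)^i\big(d\la B_i\ra-dt\big)=X_i\,dK_i,
\]
so $d\la B_i\ra=dt$. Start $B$ from $0$ at time $S$ and continue it beyond $S'$ by an independent Brownian motion. L\'evy's theorem gives the first claim.

By Lemma~\ref{lem:pathwise}, the path of $u$ during the stage is determined by $u_S$ and $B$. So are $S'-S$ and $u_{S'}$, since $u$ is continuous and $n(u_{S'})<n(u_S)$ when $S'<\infty$. As in the theorem of Yamada and Watanabe, two solutions with the same state at the start of a stage can be coupled so that they share $B$. The conditional law of the stage given $\Fi_S$ therefore depends only on $u_S$, and not on the solution. Iterating over the stages proves the remaining claims. Existence for MP($f$) is provided by Proposition~\ref{prop:lp}.
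\qed
\bigskip

Let $Q_t$ be the semigroup of the continuum voter model, described in Appendix~\ref{App:voter}.

\begin{lem}\label{lem:compare}
If $F$ is bounded and $1$-Lipschitz on $L^1(\R)$, then for $0<s<t$,
\[
\big|\E[F(v_t)]-\E[Q_{t-s}F(v_s)]\big|\le\E[\kappa_t-\kappa_s].
\]
\end{lem}

\noindent
{\bf Proof.}
For $x_1<\dots<x_{2n}$ let $U(r,x):=Q_rF(\one_{\bigcup_i(x_{2i-1},x_{2i})})$. By the Markov property of annihilating Brownian motions, $U$ solves $\partial_rU=\frac12\Delta U$ for $r>0$, and by Lemma~\ref{lem:voter}(i) we have $|\partial_{x_i}U|\le1$. The process $r\mapsto Q_{t-r}F(v_r)$ is continuous on $[s,t]$. By It\^o's formula and \eqref{stefan}, during each stage its differential is $\sum_i\partial_{x_i}U\,(dB_i+(-1)^idK_i)$. The martingale part has mean zero because $\E[n(u_s)]<\infty$, and the rest has total variation at most $\kappa_t-\kappa_s$.
\qed

\subsection{Proof of Theorem~\ref{thm:limit}}

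Every $\mu\in\MF$ is a limit of measures $u_0^L$, so existence follows from Proposition~\ref{prop:lp}. By Lemmas~\ref{lem:islands}, \ref{lem:sde} and \ref{lem:pathwise}, only uniqueness for general $\mu$ remains.

Fix $0<t_1\le\dots\le t_k$, functions $\phi_i\in C_c^\infty(\R)$, and a bounded Lipschitz function $H$ on $\R^k$. For $0<\eps<t_1$ define
\[
G_\eps(f):=\mathbf E_f\big[H\big(\la u_{t_1-\eps},\phi_1\ra,\dots,\la u_{t_k-\eps},\phi_k\ra\big)\big],\qquad f\in\Ci.
\]
This function is Lipschitz for the $L^1$ norm, uniformly in $\eps$. To see this, approximate $f,f'\in\Ci$ in $L^1$ by rescaled configurations $\eta(0),\eta'(0)$. The two systems converge in law to $\mathbf P_f$ and $\mathbf P_{f'}$, by Proposition~\ref{prop:lp} and Lemma~\ref{lem:sde}. Each of them dominates the system started from $\eta(0)\wedge\eta'(0)$, and the expected number of extra particles is constant in time. Dividing $H$ by a constant, we may thus extend $G_\eps$ to a bounded $1$-Lipschitz function on $L^1(\R)$.

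Let $u$ and $u'$ be two solutions of MP($\mu$). By Lemma~\ref{lem:initial}, they have the same deterministic $v_0$ and $w_0$. Put
\[
F(f):=G_\eps(f+P_\eps w_0),\qquad F_\delta(f):=F\big(\one_{[-1/\delta,1/\delta]}P_\delta f\big).
\]
The function $F_\delta$ is $1$-Lipschitz on $L^1(\R)$ and vaguely continuous on $\{0\le f\le1\}$. Apply Lemma~\ref{lem:compare} to $F_\delta$ between the times $s$ and $s+\eps$, and let $s\downarrow0$. The Feller property of $Q_\eps$ gives
\[
\big|\E[F_\delta(v_\eps)]-Q_\eps F_\delta(v_0)\big|\le\E[\kappa_\eps].
\]
The same holds for $u'$. Subtracting and letting $\delta\downarrow0$, we get $|\E[F(v_\eps)]-\E[F(v'_\eps)]|\le\E[\kappa_\eps]+\E[\kappa'_\eps]$. By \eqref{kappa}, $|G_\eps(u_\eps)-F(v_\eps)|\le\kappa_\eps$. Therefore
\[
\big|\E[G_\eps(u_\eps)]-\E[G_\eps(u'_\eps)]\big|\le2\E[\kappa_\eps]+2\E[\kappa_\eps']\underset{\eps\downarrow0}{\longrightarrow}0.
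\]
But $\E[G_\eps(u_\eps)]=\E[H(\la u_{t_1},\phi_1\ra,\dots,\la u_{t_k},\phi_k\ra)]$ by Lemma~\ref{lem:sde}, and likewise for $u'$. So $u$ and $u'$ have the same law.
\qed

\subsection{Proof of Theorem~\ref{thm:conv}}

Convergence in $D([0,\infty),\MF)$ follows from Proposition~\ref{prop:lp} and Theorem~\ref{thm:limit}. For the second claim, pass to a subsequence which converges almost surely and satisfies \eqref{strong}. Let $s<t$ be a time at which \eqref{strong} holds, and put $h:=t-s$. Apply \eqref{U2} conditionally on $u^L_s$, with $\delta$ arbitrarily small. Using \eqref{smoothconv} and then \eqref{twopoint}, we find for every $R$ that
\begin{align*}
\limsup_{L\to\infty}\E\int_{-R}^R\big(u^L_{t_L}-P^L_{t_L-s}u^L_s\big)^2dy&\le2\,\E\la P_hu_s,P_hz_s\ra\\
&=2\int g_{2h}(r)\,\E\int u_s(y)z_s(y+r)\,dy\,dr\le C|\mu|\sqrt{h/s}.
\end{align*}
Here $h$ can be taken arbitrarily small, and the expected mass outside $[-R,R]$ is small for large $R$. By \eqref{smoothconv}, $(u^L_{t_L})$ is therefore Cauchy in $L^1(\Omega\times\R)$. Its limit is $u_t$, since $u^L_{t_L}\to u_t$ in $\MF$ almost surely.
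\qed

\section{Survival of a small population}\label{Sect:survival}

In this section $b(1)>0$. The number of particles is a martingale with steps $\pm1$, so starting from $m$ it reaches $\eps N$ with probability about $m/(\eps N)$. We show that it rarely takes long to reach either this level or $0$. From the level $\eps N$ on, Theorem~\ref{thm:conv} applies, and for small $\eps$ the limit process is close to a voter model with at most one surviving island.

\subsection{The time spent at small population sizes}

\begin{lem}\label{lem:green}
For every finite $\eta(0)$ and every $M\ge2$,
\[
\E\int_0^\infty\one_{\{0<|\eta(t)|\le M\}}\,dt\le\frac{C\,|\eta(0)|\,M}{(\log M)^2}.
\]
\end{lem}

\noindent
{\bf Proof.}
First let $M\ge1$ be an integer and suppose that $M\le|\eta(0)|<2M$. Let $\tau$ be the exit time of $|\eta|$ from $(0,4M)$, truncated at an arbitrary finite time. Put
\[
I:=\E\int_0^\tau|\eta(t)|\,dt,\qquad R:=4+\tfrac14\log M,
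\]
and fix $r$ with $\sup_xp_r(x)\le\frac12$. The martingale $|\eta|$ has bracket $\int\sum_xb(\eta_x)\,dt$, and $\sum_xb(\eta_x)\le\|b\|_\infty|\eta|$. Hence
\begin{equation}\label{budget}
\E\int_0^\tau\sum_xb(\eta_x)\,dt\le16M^2,\qquad\E\int_0^{\tau+r}\sum_xb(\eta_x)\,dt\le CM^2.
\end{equation}
We split $I$ according to whether $(p_r*\eta)_x$ exceeds $R$. Where it does not, $\eta_x\le R/p_r(0)$. By Lemma~\ref{lem:low} with $k_0=1$ and by \eqref{budget}, these sites contribute at most $CRe^{2R}M^2\le CRM^{5/2}$. The other sites hold at most $R^{-1}\sum_x\eta_x(p_r*\eta)_x\le R^{-1}\sum_x\eta_x^2$ particles. Thus
\begin{equation}\label{split}
I\le CRM^{5/2}+\frac1R\,\E\int_0^\tau\sum_x\eta_x^2\,dt.
\end{equation}

Let $q_t$ be the transition probability of the difference of two independent walks. For $\ell>0$ let $G(x):=\int_0^\infty e^{-t/\ell^2}q_t(x)\,dt$, so that $0\le G\le C_0\ell$. Let $H(\eta)$ be the sum of $G(x-y)$ over all ordered pairs of distinct particles, with positions $x$ and $y$. The generator of $\eta$ maps $H$ to
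\[
\ell^{-2}H-\sum_x\eta_x(\eta_x-1)+G(0)\sum_xb(\eta_x).
\]
Since $0\le H\le C_0\ell|\eta|^2$, Dynkin's formula and \eqref{budget} give
\[
\E\int_0^\tau\sum_x\eta_x^2\,dt\le\Big(1+\frac{4C_0M}{\ell}\Big)I+20C_0\ell M^2.
\]
Choose $\ell:=16C_0M/R$ and insert this in \eqref{split}. We get $I\le\frac12I+CM^3/R^2+CRM^{5/2}$, so $I\le CM^3/R^2$. Removing the truncation, we see that the exit time is finite and that the expected time spent in $[M,2M)$ before it is at most $CM^2/R^2$. The exit is at $0$ with probability at least $\frac12$.

From a general $\eta(0)$, the process $|\eta|$ visits $[M,2M)$ with probability at most $|\eta(0)|/M$. By the strong Markov property, its expected total time in $[M,2M)$ is at most $C|\eta(0)|M/R^2$. Summing over dyadic levels proves the lemma.
\qed

\subsection{Small initial masses}

Let $F$ be bounded and Lipschitz on $L^1(\R)$, with $F(0)=0$. Define
\begin{equation}\label{Psi}
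\Psi_t(y):=\iint_{\alpha<\beta}F(\one_{(\alpha,\beta)})\,\frac{\beta-\alpha}{t}\,g_t(\alpha-y)\,g_t(\beta-y)\,d\alpha\,d\beta.
\end{equation}
The kernel in \eqref{Psi} has total mass $1/\sqrt{\pi t}$. The function $\Psi$ is smooth, and it and its derivatives are bounded for $t$ in a compact subset of $(0,\infty)$. Constants in this subsection may depend on $F$ and on such a range of $t$.

\begin{lem}\label{lem:small}
If $u$ solves {\rm MP($\mu$)} and $0<|\mu|=\eps\le t/2$, then $\big|\E[F(u_t)]-\la\mu,\Psi_t\ra\big|\le C\eps^{3/2}$.
\end{lem}

\noindent
{\bf Proof.}
By \eqref{bound}, $w_\eps\le P_\eps\mu\le\sqrt\eps$. Since $w_\eps$ vanishes off the islands, $w_\eps\le\sqrt\eps\,u_\eps$, and so $\E|w_\eps|\le\eps^{3/2}$. Lemma~\ref{lem:compare} gives
\[
\big|\E[F(u_t)]-\E[Q_{t-\eps}F(v_\eps)]\big|\le C\,\E\big[|w_t|+\kappa_t-\kappa_\eps\big]=C\,\E|w_\eps|\le C\eps^{3/2}.
\]
By \eqref{stefan}, the martingale $|u_t|$ has bracket $2\int_0^tn(u_s)\,ds$. Hence $\E[|v_\eps|^2]\le\E[|u_\eps|^2]\le C\eps^{3/2}$ by \eqref{twopoint}. Using Lemma~\ref{lem:voter}(ii), we can now replace $\E[Q_{t-\eps}F(v_\eps)]$ by $\E\la v_\eps,\Psi_{t-\eps}\ra$, then by $\E\la u_\eps,\Psi_{t-\eps}\ra=\la\mu,P_\eps\Psi_{t-\eps}\ra$, and then by $\la\mu,\Psi_t\ra$. Each step has error $O(\eps^{3/2})$.
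\qed

\begin{prop}\label{prop:micro}
Start the system from deterministic configurations of $m=m_L\ge1$ particles. Suppose that $m/N\to0$ and that $(N/m)u_0^L$ converges weakly to a probability measure $\nu$. Then for every $t>0$,
\[
\frac Nm\,\E[F(u^L_t)]\longrightarrow\la\nu,\Psi_t\ra.
\]
\end{prop}

\noindent
{\bf Proof.}
Fix a small $\eps>0$ and let $M:=\lceil\eps N\rceil$. In rescaled time, let $\tau$ be the exit time of the number of particles from $(0,M)$, and let $S:=\tau\wedge\sqrt\eps$. For large $L$, Lemma~\ref{lem:green} gives
\[
\P(\tau>\sqrt\eps)\le\frac{CmM}{\sqrt\eps\,L^2(\log M)^2}\le C\sqrt\eps\,\frac mN.
\]
By \eqref{drift}, there are $R_k$ such that $\E\la u^L_S,\chi_{R_k}\ra\le4^{-k}m/N$ for all $k\ge1$, along the whole sequence of $L$ under consideration. The set
\[
{\mathcal K}:=\{\mu:|\mu|\le1,\ \la\mu,\chi_{R_k}\ra\le2^{-k}\text{ for all }k\ge1\}
\]
is compact, and $\P(u^L_S\notin{\mathcal K})\le m/N$.

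Consider $\Delta:=\E[F(u^L_t)\mid\Fi_S]-\la u^L_S,\Psi_t\ra$. We always have $|\Delta|\le C|u^L_S|\le C\eps$, and in particular $\Delta=0$ if $u^L_S=0$. So the events $\{\tau>\sqrt\eps\}$ and $\{u^L_S\notin{\mathcal K}\}$ contribute at most $C\eps m/N$ to $\E|\Delta|$. It remains to consider the event that there are $M$ particles at time $S$ and $u^L_S\in{\mathcal K}$, which has probability at most $m/M$. On this event $|\Delta|\le C\eps^{3/2}+o(1)$, uniformly. Indeed, any sequence of possible values of $(S,u_S^L)$ has a subsequence converging to some $(s,\mu)$ with $s\le\sqrt\eps$ and $|\mu|=\eps$. Along it, Theorem~\ref{thm:conv} and Lemma~\ref{lem:small} apply at time $t-s$, and $\|\Psi_{t-s}-\Psi_t\|_\infty\le C\sqrt\eps$. Altogether,
\[
\limsup_{L\to\infty}\frac Nm\,\E|\Delta|\le C\sqrt\eps.
\]
By \eqref{drift}, $(N/m)\,\E\la u^L_S,\Psi_t\ra=\la\nu,\Psi_t\ra+O(\sqrt\eps)+o(1)$. The constants do not depend on $\eps$, so we can let $\eps\downarrow0$.
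\qed

\subsection{Proof of Theorem~\ref{thm:yaglom}}

We observe the system at time $L^2$. Apply Proposition~\ref{prop:micro} with $\nu=\delta_0$ to $F_\eps(f):=1\wedge(\|f\|_1/\eps)$. It shows that $(N/m)\E[F_\eps(u^L_s)]$, which is at most $1/\eps$, converges to a limit $c_\eps(s)$, and $c_\eps(s)\uparrow1/\sqrt{\pi s}$ as $\eps\downarrow0$. Hence $\liminf_L(N/m)\P(\eta(L^2)\ne0)\ge1/\sqrt\pi$.

For the upper bound, note that the survival probability decreases in time. So for $\delta\in(0,1)$,
\[
\P(\eta(L^2)\ne0)\le\frac1\delta\int_{1-\delta}^1\Big(\E[F_\eps(u^L_s)]+\P\big(0<|\eta(L^2s)|\le\eps N\big)\Big)ds.
\]
Bounded convergence and Lemma~\ref{lem:green} give
\[
\limsup_{L\to\infty}\frac Nm\,\P(\eta(L^2)\ne0)\le\frac1{\sqrt{\pi(1-\delta)}}+\frac{C\eps}\delta.
\]
Let $\eps\downarrow0$ and then $\delta\downarrow0$. Since $N=\frac12\sigma\sqrt t\log t$ when $t=L^2$, this proves \eqref{kolm}.

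Dividing the limit in Proposition~\ref{prop:micro} by the survival probability gives $\E[F(u^L_1)\mid\eta(L^2)\ne0]\to\sqrt\pi\,\Psi_1(0)$. The restriction $F(0)=0$ is removed by adding a constant, so this is the asserted convergence of the profile. Finally, \eqref{rayleigh} follows from $\P(\beta-\alpha>r)=e^{-r^2/4}$.
\qed

\subsection{Proof of Corollary~\ref{cor:palm}}

Again let $t=L^2$. Let $\varphi$ be a Lipschitz function on $\R$ with compact support. Let $G$ be a bounded function on $L^1_{\rm loc}(\R)$ which is Lipschitz for the $L^1$ norm on some bounded interval. Then
\[
F(f):=\int_0^1f(y)\,\varphi(f(y))\,G\big(f(y+\cdot)\big)\,dy
\]
has the same properties as $G$, and $F(0)=0$.

Remove all initial particles outside $[-R\sigma L,R\sigma L]$. By the monotone coupling and Chebyshev's inequality, this changes $\E[F(u^L_1)]$ by at most $C/(R^2\log L)$ for large $R$. By the ergodic theorem, the remaining configuration almost surely satisfies the assumptions of Proposition~\ref{prop:micro}, with $m_L\sim2R\theta\sigma L$ and with $\nu$ uniform on $[-R,R]$. Given this configuration, the conditional mean of $(\log L)|F(u_1^L)|$ is at most $Cm_L/L$, which is uniformly integrable. Letting $L\to\infty$ and then $R\to\infty$, we obtain for the original system
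\[
\frac{\log L}\theta\,\E[F(u^L_1)]\longrightarrow\int_\R\Psi_1(y)\,dy=\varphi(1)\iint_{\alpha<0<\beta}G(\one_{(\alpha,\beta)})\,(\beta-\alpha)\,g_2(\beta-\alpha)\,d\alpha\,d\beta.
\]
The last kernel is the probability density in the corollary. By stationarity, the left side equals
\[
\widehat\E_t\Big[\varphi\big(u^L_1(0)\big)\,G\Big(u^L_1\Big(\frac U{\sigma L}+\cdot\Big)\Big)\Big]+O(L^{-1}),
\]
where $U$ is an independent uniform variable on $[0,1]$. Taking $G=1$ shows that $u^L_1(0)\to1$ in probability under $\widehat\P_t$. General $G$ then gives the convergence of the profile, since the vanishing shift does not affect a limit in $L^1_{\rm loc}(\R)$.
\qed

\appendix

\section{Uniqueness for the free boundary problem}\label{App:unique}

The following deterministic lemma adapts the classical $L^1$ contraction argument for the Stefan problem. It needs no regularity of the boundaries beyond continuity.

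\begin{lem}\label{lem:pathwise}
Let $B_1,\dots,B_{2n}$ be continuous functions on $[0,\zeta)$. For given $X(0)$ and $w_0$, the system \eqref{stefan} has at most one solution on $[0,\zeta)$ in which $X_1<\dots<X_{2n}$, the $K_i$ are continuous and non-decreasing with $K_i(0)=0$, and $w_t\ge0$ is integrable and weakly continuous in $t$.
\end{lem}

\noindent
{\bf Proof.}
Let $(X,K,w)$ and $(X',K',w')$ be two solutions. By continuity, it suffices to show that they agree for a short time. We may thus assume that, for $i\ne k$, the points $X_i,X_i'$ stay at distance at least $c>0$ from $X_k,X_k'$. Put
\[
Y_i:=K_i-K'_i=(-1)^i(X_i-X_i'),\qquad D_t:=(w_t-w_t')*j_\delta,\qquad0<\delta<c/2.
\]
For each $y$, the function $t\mapsto D_t(y)$ is continuous and of finite variation, with
\[
dD_t(y)=\tfrac12D_t''(y)\,dt-\sum_i\big(j_\delta(y-X_i)\,dK_i-j_\delta(y-X_i')\,dK_i'\big).
\]
The differential of a continuous function of finite variation vanishes on the zero set of that function. Hence $d|D_t(y)|=\varsigma(t,y)\,dD_t(y)$ for any measurable $\varsigma$ with $|\varsigma|\le1$ which equals the sign of $D$ where $D\ne0$. If $Y_i(t)>2\delta$, then $w'_t*j_\delta$ vanishes within distance $\delta$ of $X_i(t)$, and we can take $\varsigma=1$ there. If $Y_i(t)<-2\delta$, we likewise take $\varsigma=-1$ within distance $\delta$ of $X'_i(t)$.

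Integrate over $y$. Kato's inequality gives $\int\varsigma D''_t\,dy\le0$. The $i$-th boundary term contributes at most $-d|Y_i|$ on $\{|Y_i|>2\delta\}$. On $\{Y_i=0\}$ we have $X_i=X_i'$ and $dK_i=dK_i'$, so it contributes $0=-d|Y_i|$. At the remaining times it contributes at most $dK_i+dK'_i$. Therefore
\[
\|D_t\|_1+\sum_i|Y_i(t)|\le2\sum_i\int_0^t\one_{\{0<|Y_i|\le2\delta\}}\,(dK_i+dK_i').
\]
The right side tends to $0$ as $\delta\downarrow0$.
\qed

\section{The continuum voter model}\label{App:voter}

We use the following known result, see \cite[Thm.~4.1, Prop.~5.1]{E97}, \cite{DEFKZ00} and \cite[Sect.~3]{HOV21}. On the compact space of measurable functions $\R\to[0,1]$, with the vague topology, there is a Feller semigroup $(Q_t)$ which is in moment duality with coalescing Brownian motions. Started from the indicator of a finite union of bounded intervals, the process remains of this form, and the endpoints of the intervals move as annihilating standard Brownian motions.

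Part (ii) below rests on a negative correlation property of the kind found by Arratia \cite{A81}.

\begin{lem}\label{lem:voter}
Let $A,A'$ be finite unions of bounded intervals, and let $F$ be bounded and Lipschitz on $L^1(\R)$.
\begin{itemize}
\item[\rm(i)] $|Q_tF(\one_A)-Q_tF(\one_{A'})|\le{\rm Lip}(F)\,\|\one_A-\one_{A'}\|_1$.
\item[\rm(ii)] If $F(0)=0$ and $\Psi_t$ is given by \eqref{Psi}, then $\big|Q_tF(\one_A)-\int_A\Psi_t\big|\le2\|F\|_\infty|A|^2/(\pi t)$.
\end{itemize}
\end{lem}

\noindent
{\bf Proof.}
Given disjoint bounded intervals $J_1,\dots,J_k$, run coalescing Brownian motions from all their endpoints. Let $J_i(t)$ be the open interval, possibly empty, between the paths from the ends of $J_i$, and let $\ell_i(t)$ be its length. The indicator of any union of the $J_i(t)$ evolves according to $Q_t$. Each $\ell_i$ is a Brownian motion of variance $2$ absorbed at $0$, and so a martingale. Choosing the $J_i$ so that both $A$ and $A'$ are such unions gives (i).

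For (ii), let the $J_i$ partition $A$, and let $Z$ be the number of non-empty $J_i(t)$. Let $q(r,\ell)\le\ell/\sqrt{\pi r}$ be the probability that an interval of length $\ell$ survives for time $r$. It increases in $\ell$. For $i\ne i'$ we have $d\la\ell_i,\ell_{i'}\ra\le0$, since two non-empty intervals can share only the right end of one and the left end of the other. So $q(t-r,\ell_i(r))\,q(t-r,\ell_{i'}(r))$ is a supermartingale, and $\E[Z(Z-1)]\le|A|^2/(\pi t)$. Since $F(0)=0$,
\[
\Big|F\big(\one_{\bigcup_iJ_i(t)}\big)-\sum_iF\big(\one_{J_i(t)}\big)\Big|\le2\|F\|_\infty Z(Z-1).
\]
If $J_i=(y,y+h)$, the Karlin--McGregor formula \cite{KM59} says that the endpoints of $J_i(t)$ have density
\[
g_t(\alpha-y)\,g_t(\beta-y-h)-g_t(\alpha-y-h)\,g_t(\beta-y)\qquad\text{on }\{\alpha<\beta\}.
\]
Hence $\E[F(\one_{J_i(t)})]=h\Psi_t(y)+O(h^2)$. Letting the mesh of the partition tend to $0$ proves (ii).
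\qed

\end{document}
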